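\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mythm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\past}{\operatorname{past}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Simplicial volume and $\mathrm L^p$-measure equivalence}
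\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We decide whether the simplicial volume of closed aspherical manifolds is proportional under measure equivalence of fundamental groups. In general it is not. In dimension $6$ and in every dimension at least $8$, we construct closed aspherical manifolds with unbounded simplicial volumes whose fundamental groups are orbit equivalent, with cocycles in $\Lp^p$ for all $p<1$. On the other hand, a transfer operator on polynomial cochains shows that proportionality does hold, for manifolds of equal dimension, once the integrability of the coupling reaches an exponent given by the filling functions. For nonpositively curved $n$-manifolds, $\Lp^{n-1}$ is enough.

\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 37A20, 57N65, 20J06, 20F65, 53C23.

\vspace*{2mm}\noindent Keywords and Phrases: Measure equivalence, simplicial volume, aspherical manifolds, polynomial cohomology, filling functions.
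\end{abstract}

\tableofcontents

\section*{Introduction}

Two countable groups $\G$ and $\La$ are \textit{measure equivalent} (\textit{ME}) when they have commuting actions on a measure space $(\Omega,m)$ with fundamental domains $X_\G$ and $X_\La$ of finite measure \cite[0.5.E]{Gro93}. Two lattices in the same locally compact group give one example. Two free probability measure preserving actions with the same orbits give another, called an \textit{orbit equivalence} (\textit{OE}), in which $X_\G=X_\La$. Definitions are recalled in Section \ref{sec:prelim}, and \cite{Fur11} is a general reference.

The ratio $m(X_\La)/m(X_\G)$ plays the role of the index of a subgroup. One may therefore ask, for any invariant of closed aspherical manifolds that is multiplicative in finite covers, whether it scales by this ratio. Gaboriau proved that the $\ell^2$-Betti numbers do, and hence so does the Euler characteristic \cite{Gab02}. This article answers the question for the simplicial volume $\|M\|$. All manifolds are smooth, connected, oriented and of positive dimension.

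\paragraph{Proportionality principles for simplicial volume}
Let $M$ and $N$ be closed aspherical manifolds with fundamental groups $\G$ and $\La$. The identity in question is
\begin{equation}\label{eq:star}\tag{$\star$}
\frac{\|M\|}{m(X_\G)}=\frac{\|N\|}{m(X_\La)}.
\end{equation}
The earlier results all restrict the coupling. \\
$\bullet$ (Gromov, Thurston) Simplicial volume is proportional to Riemannian volume among closed manifolds with a common Riemannian universal cover \cite{Gro82}. \\
$\bullet$ (Bader--Furman--Sauer) Identity \eqref{eq:star} holds for $\Lp^1$-couplings when $\G$ and $\La$ are word hyperbolic. The same authors treat bounded couplings between manifolds of positive simplicial volume \cite{BFS13a}. \\
$\bullet$ (L\"oh--Pagliantini) There is a version for bounded couplings of Gromov's integral foliated simplicial volume \cite{LP16}.

To our knowledge, these results have left both parts of the following question open.

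\begin{question}
Does \eqref{eq:star} hold for every ME coupling, as it does for the Euler characteristic? If not, how much integrability ensures it when the groups are not hyperbolic?
\end{question}

The answer to the first part is negative, by an arbitrarily large factor.

\begin{mythm}\label{thm:counter}
Let $n=6$ or $n\geq 8$. There exist closed aspherical $n$-manifolds $M_1,M_2,\dots$ and a constant $c>0$ such that:
\begin{enumerate}
\item[(1)] $\|M_d\|\geq c\,d$ for all $d$;
\item[(2)] for all $d,d'$, the groups $\pi_1(M_d)$ and $\pi_1(M_{d'})$ are orbit equivalent, with both cocycles in $\Lp^p$ for every $p<1$.
\end{enumerate}
For $n=6$, the manifolds $M_d$ all have the same nonzero Euler characteristic.
\end{mythm}

For $n=6$, Gaboriau's theorem forces $m(X_\G)=m(X_\La)$ in \textit{every} coupling between two of these groups, so no other choice of coupling restores \eqref{eq:star}. The theorem also applies to the invariants that bound simplicial volume from above.

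\begin{cor}\label{cor:others}
Among closed aspherical manifolds of dimension $6$, or of a fixed dimension at least $8$, the integral foliated simplicial volume, the minimal volume and the minimal volume entropy are unbounded on a single orbit equivalence class of fundamental groups.
\end{cor}

\paragraph{Proportionality under integrability}
The second part of the question is governed by isoperimetry. Let $K$ be a finite aspherical complex of dimension $k$. Suppose that its combinatorial filling functions satisfy $\mathrm{cFV}^j(t)\lesssim t^{d_j}$, with $d_j\geq1$, for $2\leq j\leq k$. We then call $d_2d_3\cdots d_k$ a \textit{filling exponent} of $K$.

\begin{mythm}\label{thm:prop}
Let $M$ and $N$ be closed aspherical manifolds with fundamental groups $\G$ and $\La$ and with filling exponents $p$ and $q$. Consider an ME coupling that is $\Lp^p$ on $\G$ and $\Lp^q$ on $\La$.
\begin{enumerate}
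\item[(1)] If $\dim M=\dim N$, then \eqref{eq:star} holds.
\item[(2)] If $\dim M<\dim N$, then $\|N\|=0$.
\end{enumerate}
\end{mythm}

The coupling need not be ergodic or cobounded, and in (1) neither simplicial volume is assumed to be positive. For hyperbolic groups we can take $p=q=1$, which recovers the theorem of Bader, Furman and Sauer. The main new case is the following.

\begin{cor}\label{cor:npc}
Let $M$ and $N$ be closed nonpositively curved manifolds of dimension $n\geq2$. Then \eqref{eq:star} holds for every $\Lp^{n-1}$-ME coupling of their fundamental groups. In particular, if such a coupling exists, then $\|M\|>0$ if and only if $\|N\|>0$.
\end{cor}

There is also a version of Theorem \ref{thm:prop} for arbitrary filling functions, in which $t^p$ is replaced by a function depending on the manifold (Theorem \ref{thm:general}).

\paragraph{Polynomial cochains and transfer}
The method comes from L\'opez Neumann and Paucar \cite{LNP25}, who build on work of Ji--Ramsey \cite{JR09}, Bader--Sauer \cite{BS23} and Shalom \cite{Sha04}. Their idea is to record the degree of growth of cochains. The filling functions determine which degree is needed to compute cohomology, and a coupling with matching integrability moves cochains of that degree from one group to the other. They apply this to Betti numbers of nilpotent groups.

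Their transfer acts on cochains with $\Lp^2$ coefficients, and its estimate involves the cardinalities of spheres. An $\Lp^p$ hypothesis thus suffices only for groups of polynomial growth, where simplicial volume vanishes. We start instead from a bounded cocycle. It induces to a cocycle with $\Lp^\infty$ coefficients, as in Monod--Shalom \cite{MS06}. The filling functions then produce a primitive of polynomial growth with coefficients still in $\Lp^\infty$, and on such cochains the transfer converges whatever the volume growth. Combined with an integer-valued degree in the manner of \cite{BFS13a}, this gives a one-sided statement in which $\La$ is arbitrary.

\begin{mythm}\label{thm:degree}
Let $K$ be a finite aspherical complex with fundamental group $\G$ and filling exponent $p$. Let $\La$ be a countable group with an ME coupling to $\G$ that is $\Lp^p$ on $\G$. Let $\alpha\in H_n(\La;\Z)$, with $n\geq1$.
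\begin{enumerate}
\item[(1)] If $\dim K<n$, then $\|\alpha\|_1=0$.
\item[(2)] If $K=M$ is a closed $n$-manifold, there is a $(\G\times\La)$-invariant function $D\colon\Omega\to\Z$, integrable on $X_\La$, such that
\[
m(X_\G)\,\|\alpha\|_1=\|M\|\int_{X_\La}|D|\dd m .
\]
If $\|\alpha\|_1>0$, then $D\neq0$ almost everywhere.
\end{enumerate}
\end{mythm}

The exponent in (1) is optimal for every $n\geq 2$ (Section \ref{sec:sharp}).

\paragraph{The counterexamples}
For $K$ a graph, Theorem \ref{thm:degree}(1) says that a closed hyperbolic surface group is not $\Lp^1$-ME to a free group. Below $\Lp^1$ such couplings exist, and the fundamental class of the surface is lost. We exploit this loss.

Let $W$ be a closed hyperbolic $3$-manifold that fibres over the circle. We pull back the bundle $W\times W\to T^2$ along a map of degree $d$ from the surface of genus $3$. The simplicial volume of the total space grows at least linearly in $d$. We then replace the surface group by a free group, through an orbit equivalence that respects the monodromy. Over a free group the monodromy no longer depends on $d$, up to a change of basis.

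The orbit equivalence is a quantitative form of Gaboriau's theorem that the boundary curve of a punctured torus is a measure free factor \cite{Gab05}. It uses one-ended forests in a dual graph, as in Conley--Gaboriau--Marks--Tucker-Drob \cite{CGMT}, and edge sliding, as in Hjorth \cite{Hjo06}. We give a full proof, since we need control of both the monodromy and the moments.

\paragraph{What remains open}
The manifolds of Theorem \ref{thm:counter} have positive simplicial volume, and we do not know whether \textit{vanishing} of simplicial volume is invariant under arbitrary ME. We do not know whether $\Lp^1$ is always enough in Theorem \ref{thm:prop}, nor whether counterexamples exist in nonpositive curvature or in dimensions $4$, $5$ and $7$. In Theorem \ref{thm:prop}(2) we obtain no information about $\|M\|$.

\paragraph{Outline of the paper}
Section \ref{sec:prelim} fixes conventions on couplings, simplicial volume and filling functions. Section \ref{sec:straight} compares the bar complex with the simplicial chain complex, keeping track of norms. Section \ref{sec:transfer} defines induction and transfer and proves Theorem \ref{thm:degree}. Section \ref{sec:app} deduces Theorem \ref{thm:prop} and Corollary \ref{cor:npc} and discusses the exponent. Section \ref{sec:counter}, which depends only on Section \ref{sec:prelim}, proves Theorem \ref{thm:counter} and Corollary \ref{cor:others}.

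\section{Preliminaries}\label{sec:prelim}

\subsection{Measure equivalence}

\begin{defn}
An \textit{ME coupling} of countable groups $\G$ and $\La$ is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$, with commuting measure preserving actions of $\G$ and $\La$, and Borel sets $X_\G$, $X_\La$ of finite measure such that
\[
\Omega=\bigsqcup_{\g\in\G}\g X_\G=\bigsqcup_{\la\in\La}\la X_\La .
\]
\end{defn}

We discard invariant null sets without comment. Define $\pi_\G\colon\Omega\to\G$ by $\pi_\G(\g x)=\g$ for $x\in X_\G$, and define $\pi_\La$ likewise. Each $\om\in\Omega$ gives two maps
\[
\varphi_\om\colon\La\to\G,\quad \varphi_\om(\la)=\pi_\G(\la^{-1}\om),
\qquad
\psi_\om\colon\G\to\La,\quad \psi_\om(\g)=\pi_\La(\g^{-1}\om).
\]
Since the actions commute,
\begin{equation}\label{eq:equiv}
\varphi_{\g\la\om}(\la\la')=\g\,\varphi_\om(\la'),\qquad
\psi_{\g\la\om}(\g\g')=\la\,\psi_\om(\g').
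\end{equation}
A $\G$-invariant function has the same integral over every fundamental domain of $\G$, in particular over $X_\G$ and $\la X_\G$. The same holds with the roles of the groups exchanged.

\begin{defn}
Suppose that $\G$ is finitely generated, with word length $|\cdot|$, and let $p>0$. The coupling is \textit{$\Lp^p$ on $\G$} if $\int_{X_\G}|\varphi_\om(\la)|^p\dd m<\infty$ for all $\la\in\La$. It is an \textit{$\Lp^p$-ME coupling} if it is $\Lp^p$ on both groups.
\end{defn}

\paragraph{Orbit equivalence}
Suppose that $\G$ and $\La$ act freely on a standard probability space $(X,\mu)$, preserving $\mu$ and with the same orbits. The \textit{cocycle from $\La$ to $\G$} is the map $A\colon\La\times X\to\G$ defined by $A(\la,x)x=\la x$. The orbit relation is an ME coupling, with the diagonal as a common fundamental domain. This coupling is $\Lp^p$ on $\G$ exactly when $|A(\la,\cdot)|\in\Lp^p(X)$ for all $\la$.

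The identity $A(\la\la',x)=A(\la,\la'x)A(\la',x)$ shows that it suffices to check this on generators. It also shows that an $\Lp^1$ cocycle between finitely generated groups satisfies $\int|A(\la,x)|\dd\mu\leq C|\la|$. We need one instance of the composition of couplings; see \cite{DKLMT} for the general theory.

\begin{lem}\label{lem:compose}
Let $\G_1,\G_2,H$ be finitely generated groups and $0<p<1$. Suppose that each $\G_i$ is orbit equivalent to $H$, with an $\Lp^p$ cocycle $A_i$ from $\G_i$ to $H$ and an $\Lp^1$ cocycle $A_i'$ from $H$ to $\G_i$. Then $\G_1$ and $\G_2$ have an orbit equivalence, whose construction does not involve $p$, with both cocycles in $\Lp^p$.
\end{lem}

\begin{proof}
Let $X_1,X_2$ be the two probability spaces, and let $H$ act diagonally on $X_1\times X_2$. The formula $\g(x_1,x_2)=(\g x_1,A_1(\g,x_1)x_2)$ defines a free measure preserving action of $\G_1$ with the same orbits as $H$. Define an action of $\G_2$ symmetrically. The cocycle from $\G_1$ to $\G_2$ is $A_2'(A_1(\g,x_1),x_2)$. Jensen's inequality in the variable $x_2$ gives
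\[
\iint|A_2'(A_1(\g,x_1),x_2)|^p\dd x_2\dd x_1\leq\int\big(C|A_1(\g,x_1)|\big)^p\dd x_1<\infty .
\]
The other cocycle is treated in the same way.
\end{proof}

\subsection{Simplicial volume}

Let $C_j(\G)$ be the free abelian group on the tuples $(\g_0,\dots,\g_j)$, with the diagonal action, the usual boundary $\partial$ and the $\ell^1$-norm. A class $\alpha\in H_n(\G;\Z)$ is represented by a chain $z\in C_n(\G)$ whose boundary is a finite sum of terms $\g y-y$. A real cochain is a function on tuples, extended linearly, and its coboundary is $d\kappa=\kappa\circ\partial$. An invariant cocycle $\kappa$ pairs with $\alpha$ by $\langle\kappa,\alpha\rangle=\kappa(z)$.

We write $\|\alpha\|_1$ for the $\ell^1$-seminorm of the image of $\alpha$ in real homology. By the Hahn--Banach theorem,
\begin{equation}\label{eq:dual}
\|\alpha\|_1=\sup\{\langle\kappa,\alpha\rangle:\ \kappa\text{ an invariant cocycle},\ \|\kappa\|_\infty\leq1\}.
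\end{equation}
If $M$ is closed and aspherical, then $\|M\|$ is the seminorm of $[M]\in H_n(\pi_1(M);\Z)$. We use the following facts from \cite{Gro82}. \\
$\bullet$ If there is a map $M\to M'$ of degree $d$, then $\|M\|\geq|d|\,\|M'\|$. \\
$\bullet$ We have $\|M\times M'\|\geq\|M\|\,\|M'\|$. \\
$\bullet$ Closed hyperbolic manifolds of dimension at least $2$ have positive simplicial volume. \\
$\bullet$ If $\pi_1(M)$ is amenable, then $\|M\|=0$.

\subsection{Filling functions}

Let $K$ be a finite connected aspherical simplicial complex of dimension $k\geq1$, and let $C_*(\widetilde K)$ be the integral simplicial chain complex of its universal cover. Closed manifolds are regarded as such complexes through a smooth triangulation.

For $j\geq2$ and $d\geq1$, we write $\mathrm{cFV}^j(t)\lesssim t^d$ if there is $C$ such that every cycle $z\in C_{j-1}(\widetilde K)$ bounds a chain in $C_j(\widetilde K)$ of norm at most $C\|z\|_1^d$. This condition depends only on $\pi_1(K)$; see \cite[Section 1.2]{LNP25}.

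\begin{defn}
A \textit{filling exponent} of $K$ is a product $d_2\cdots d_k$, where $d_j\geq1$ and $\mathrm{cFV}^j(t)\lesssim t^{d_j}$ for each $j$. The empty product is $1$.
\end{defn}

For word hyperbolic groups all filling functions are linear \cite{Lan00}, so $1$ is a filling exponent.

\begin{lem}\label{lem:npc}
Let $M$ be a closed nonpositively curved manifold of dimension $n\geq2$ with nonamenable fundamental group. Then $n-1$ is a filling exponent of $M$.
\end{lem}

\begin{proof}
The Euclidean isoperimetric inequalities hold in $\widetilde M$ \cite{Gro83,Wen05}. By the deformation theorem \cite[Chapter 10]{ECH}, we can take $d_j=j/(j-1)$ for $2\leq j\leq n-1$. The product of these numbers is $n-1$.

It remains to see that we can take $d_n=1$. Orient the $n$-simplices of $\widetilde M$ coherently, and view an $n$-chain $b$ as a finitely supported function on the vertices of the dual graph. Then $\|\partial b\|_1$ is the $\ell^1$-norm of the gradient of $b$. The dual graph has bounded degree and is quasi-isometric to $\pi_1(M)$, so its Cheeger constant $h$ is positive. The coarea formula gives $\|\partial b\|_1\geq h\|b\|_1$.
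\end{proof}

\section{Chain maps of controlled growth}\label{sec:straight}

In this section and the next, $K$ is a finite connected aspherical simplicial complex of dimension $k\geq 1$ and $\G=\pi_1(K)$. The diameter of a tuple in $\G$ is measured in a left-invariant word metric. The first proposition is the integral form of the estimate in \cite[Section 2.3]{LNP25}.

\begin{prop}\label{prop:g}
There exist an equivariant, augmentation preserving chain map $g\colon C_*(\G)\to C_*(\widetilde K)$ and a nondecreasing function $\Phi\colon[0,\infty)\to[1,\infty)$ such that
\[
\|g\tau\|_1\leq\Phi(\diam\tau)\quad\text{for every tuple }\tau .
\]
If $p$ is a filling exponent of $K$, we can take $\Phi(t)=C(1+t)^p$.
\end{prop}

\begin{proof}
Fix a vertex $v_0$ and put $g(\g)=\g v_0$. Let $g(1,\g)$ be a shortest edge path from $v_0$ to $\g v_0$. For $j\geq 2$ and $\tau=(1,\g_1,\dots,\g_j)$, let $g\tau$ be a filling of least norm of the cycle $g\partial\tau$. In each degree, extend equivariantly.

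The map $g$ vanishes in degrees above $k$. In each degree there are finitely many orbits of tuples of bounded diameter, so a function $\Phi$ exists.

Now let $p=d_2\cdots d_k$. The norm of $g\tau$ is at most linear in $\diam\tau$ in degree $1$. In degree $j$ we have $\|g\tau\|_1\leq C\|g\partial\tau\|_1^{d_j}$, and the faces of $\tau$ have diameter at most $\diam\tau$. By induction $\|g\tau\|_1\leq C_j(1+\diam\tau)^{d_2\cdots d_j}$, and $d_2\cdots d_j\leq p$.
\end{proof}

We call any such $\Phi$ a \textit{growth function} of $K$, and we fix $g$ and $\Phi$. We also fix an equivariant, augmentation preserving chain map $i\colon C_*(\widetilde K)\to C_*(\G)$. It exists because $C_*(\widetilde K)$ is free over $\Z\G$ and $C_*(\G)$ is a resolution of $\Z$. It is bounded for the $\ell^1$-norms because $K$ is finite.

\begin{prop}\label{prop:homotopy}
There are equivariant homomorphisms $h\colon C_j(\G)\to C_{j+1}(\G)$ and constants $C_j$ such that
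\[
ig-\mathrm{Id}=\partial h+h\partial
\qquad\text{and}\qquad
\|h\tau\|_1\leq C_j\,\Phi(\diam\tau)\quad\text{for }\tau\in\G^{j+1}.
\]
\end{prop}

\begin{proof}
For a chain $y$, let $\g*y$ be obtained by inserting $\g$ at the start of each tuple of $y$. This preserves the norm, and $\partial(\g*y)=y$ whenever $y$ is a reduced cycle. For $\tau=(\g_0,\dots,\g_j)$, define inductively
\[
h\tau=\g_0*(ig\tau-\tau-h\partial\tau),
\]
omitting the last term when $j=0$. The chain in brackets is a reduced cycle, by the homotopy identity in degree $j-1$. This gives the identity in degree $j$, and the formula is equivariant. Finally $\|h\tau\|_1\leq C\Phi(\diam\tau)+1+\|h\partial\tau\|_1$, so the bound follows by induction.
\end{proof}

\section{Induction and transfer}\label{sec:transfer}

Let $\La$ be a countable group and $(\Omega,m)$ an ME coupling of $\G$ and $\La$. We apply $\varphi_\om$ and $\psi_\om$ to tuples entry by entry, which makes them chain maps.

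\begin{defn}
The coupling is \textit{$\Phi$-integrable on $\G$} if
\[
\int_{X_\G}\Phi(\diam\varphi_\om\sigma)\dd m<\infty\quad\text{for every tuple $\sigma$ in $\La$}.
\]
\end{defn}

We have $\diam\varphi_\om(\la_0,\dots,\la_j)\leq2\max_l|\varphi_\om(\la_l)|$. So for $\Phi(t)=C(1+t)^p$, any coupling that is $\Lp^p$ on $\G$ is $\Phi$-integrable on $\G$. \textit{We assume $\Phi$-integrability on $\G$ throughout this section.}

\subsection{The transfer operator}

A \textit{measured $j$-cochain} is a measurable function $(\om,\tau)\mapsto B_\om(\tau)$ on $\Omega\times\G^{j+1}$ such that
\begin{equation}\label{eq:cochain}
B_{\g\la\om}(\g\tau)=B_\om(\tau)\qquad(\g\in\G,\ \la\in\La).
\end{equation}
Its coboundary is taken for each $\om$ separately. We say that $B$ has \textit{growth $\Phi$} if $|B_\om(\tau)|\leq C\Phi(\diam\tau)$, with $C$ independent of $\om$ and $\tau$. When $\Phi$ is a polynomial, these are the polynomial cochains of \cite{LNP25} with coefficients in $\Lp^\infty(\Omega/\La)$.

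\begin{defn}
The \textit{transfer} of a measured cochain $B$ of growth $\Phi$ is the real cochain on $\La$ given by
\[
TB(\sigma)=\int_{X_\G}B_\om(\varphi_\om\sigma)\dd m(\om).
\]
\end{defn}

\begin{lem}\label{lem:T}
The cochain $TB$ is well defined and $\La$-invariant, and $TdB=dTB$. If $B$ is bounded, then $\|TB\|_\infty\leq m(X_\G)\|B\|_\infty$.
\end{lem}

\begin{proof}
The integral converges by $\Phi$-integrability. By \eqref{eq:equiv} and \eqref{eq:cochain}, the integrand is $\G$-invariant and $B_{\la\om}(\varphi_{\la\om}(\la\sigma))=B_\om(\varphi_\om\sigma)$. Computing $TB(\la\sigma)$ on the fundamental domain $\la X_\G$ therefore gives $TB(\sigma)$. The cochain $dB$ also has growth $\Phi$, and $\varphi_\om$ commutes with $\partial$. The last assertion is clear.
\end{proof}

\subsection{Induction of bounded cocycles}

Let $\kappa$ be a bounded invariant $n$-cocycle on $\La$, with $n\geq 1$, and let $E\subset\Omega$ be a $(\G\times\La)$-invariant Borel set. Put
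\[
(I_E\kappa)_\om(\tau)=\mathbf 1_E(\om)\,\kappa(\psi_\om\tau).
\]
By \eqref{eq:equiv}, this is a measured cocycle, and it is bounded by $\|\kappa\|_\infty$.

\begin{lem}\label{lem:TI}
For every $\alpha\in H_n(\La;\Z)$ we have $\langle TI_E\kappa,\alpha\rangle=m(E\cap X_\G)\,\langle\kappa,\alpha\rangle$.
\end{lem}

\begin{proof}
Put $\chi_\om=\psi_\om\circ\varphi_\om\colon\La\to\La$. By \eqref{eq:equiv}, we have $\chi_{\g\la\om}(\la\la')=\la\chi_\om(\la')$. The prism operator
\[
P_\om(\la_0,\dots,\la_j)=\sum_{l=0}^j(-1)^l\big(\la_0,\dots,\la_l,\chi_\om(\la_l),\dots,\chi_\om(\la_j)\big)
\]
satisfies $\chi_\om-\mathrm{Id}=\partial P_\om+P_\om\partial$. Since $\kappa$ is bounded, the formula
\[
\theta(\sigma)=\int_{E\cap X_\G}\kappa(P_\om\sigma)\dd m
\]
defines an $(n-1)$-cochain. It is $\La$-invariant by the argument of Lemma \ref{lem:T}. As $\kappa$ is a cocycle, $TI_E\kappa-m(E\cap X_\G)\kappa=d\theta$.
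\end{proof}

\subsection{The cycle associated with a homology class}

For a chain $y$ in $\widetilde K$ and an oriented simplex $e$, let $\langle y,e\rangle$ be the coefficient of $e$ in $y$. For $y\in C_j(\La)$, consider the formal sum
\[
Z_\om(y)=\sum_{\la\in\La}g\,\varphi_\om(\la y).
\]

\begin{lem}\label{lem:Z}
For almost every $\om$ this sum is locally finite, and each coefficient $\langle Z_\om(y),e\rangle$ is integrable on $X_\La$. Moreover
\[
Z_{\g\la\om}(y)=\g Z_\om(y),\qquad Z_\om(\la y)=Z_\om(y),\qquad\partial Z_\om(y)=Z_\om(\partial y).
\]
\end{lem}

\begin{proof}
By \eqref{eq:equiv}, we have $\varphi_\om(\la y)=\varphi_{\la^{-1}\om}(y)$ and $\varphi_{\g^{-1}\om}(y)=\g^{-1}\varphi_\om(y)$. Decomposing $\Omega$ into translates of $X_\La$, and then into translates of $X_\G$, we get
\begin{equation}\label{eq:unfold}
\int_{X_\La}\sum_{\la}|\langle g\varphi_\om(\la y),e\rangle|\dd m
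=\int_\Omega|\langle g\varphi_\om y,e\rangle|\dd m
=\int_{X_\G}\sum_{\g}|\langle g\varphi_\om y,\g e\rangle|\dd m .
\end{equation}
The right side is at most $\int_{X_\G}\|g\varphi_\om y\|_1\dd m$, which is finite by Proposition \ref{prop:g} and $\Phi$-integrability. The coefficients are integers, so almost surely only finitely many terms involve $e$. The first two identities follow by reindexing the sum. The third holds because $\widetilde K$ is locally finite and $g\varphi_\om$ is a chain map.
\end{proof}

Fix $\alpha\in H_n(\La;\Z)$, with $n\geq 1$, and a chain $z$ representing it. Put $Z_\om=Z_\om(z)$. Since $\partial z$ is a finite sum of terms $\la y-y$, Lemma \ref{lem:Z} shows that $Z_\om$ is a locally finite integral $n$-cycle in $\widetilde K$. Let $\mathcal E$ be a set of oriented lifts of the $n$-simplices of $K$, one for each simplex.

\begin{prop}\label{prop:pairing}
For every bounded measured $n$-cocycle $B$,
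\[
\langle TB,\alpha\rangle=\sum_{e\in\mathcal E}\int_{X_\La}\langle Z_\om,e\rangle\,B_\om(ie)\dd m .
\]
\end{prop}

\begin{proof}
Because $B$ is a cocycle, Proposition \ref{prop:homotopy} gives $B\circ ig-B=d(B\circ h)$. Because $B$ is bounded, both $B\circ ig$ and $B\circ h$ are measured cochains of growth $\Phi$. By Lemma \ref{lem:T}, the cocycles $TB$ and $T(B\circ ig)$ differ by the coboundary of the invariant cochain $T(B\circ h)$. Hence
\begin{align*}
\langle TB,\alpha\rangle
&=\int_{X_\G}B_\om(ig\varphi_\om z)\dd m
=\sum_{e\in\mathcal E}\sum_{\g\in\G}\int_{X_\G}\langle g\varphi_\om z,\g e\rangle\,B_\om(\g\,ie)\dd m\\
&=\sum_{e\in\mathcal E}\int_\Omega\langle g\varphi_\om z,e\rangle\,B_\om(ie)\dd m
=\sum_{e\in\mathcal E}\int_{X_\La}\langle Z_\om,e\rangle\,B_\om(ie)\dd m .
\end{align*}
The last two steps are the changes of variables in \eqref{eq:unfold}, together with \eqref{eq:cochain}. All sums and integrals converge absolutely by \eqref{eq:unfold}.
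\end{proof}

\subsection{The degree formula}

The next statement contains Theorem \ref{thm:degree}, by the last assertion of Proposition \ref{prop:g}.

\begin{thm}\label{thm:degreePhi}
The conclusions of Theorem \ref{thm:degree} hold for every finite aspherical complex $K$ and every coupling that is $\Phi$-integrable on $\G$, where $\Phi$ is a growth function of $K$.
\end{thm}

\begin{proof}
(1) If $\dim K<n$, then $\mathcal E$ is empty. Proposition \ref{prop:pairing} and Lemma \ref{lem:TI}, with $E=\Omega$, give $\langle\kappa,\alpha\rangle=0$ for every bounded invariant cocycle $\kappa$. So $\|\alpha\|_1=0$ by \eqref{eq:dual}.

(2) Orient the simplices in $\mathcal E$ by the orientation of $M$. Since $\widetilde M$ is a connected oriented $n$-manifold, the cycle $Z_\om$ is an integer multiple $D(\om)$ of its locally finite fundamental cycle. The group $\G$ preserves the orientation. By Lemma \ref{lem:Z}, the function $D$ is therefore $(\G\times\La)$-invariant and integrable on $X_\La$.

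For a bounded measured $n$-cocycle $B$, put
\[
\overline B(\tau)=\int_{X_\La}D(\om)B_\om(\tau)\dd m .
\]
The integrand is $\La$-invariant, so $\overline B$ is a bounded $\G$-invariant cocycle. The chain $\sum_{e\in\mathcal E}ie$ represents $[M]$. Thus Proposition \ref{prop:pairing} reads
\begin{equation}\label{eq:degree}
\langle TB,\alpha\rangle=\langle\overline B,[M]\rangle .
\end{equation}
We apply this to two kinds of cocycles.

First let $B=I_E\kappa$, where $\|\kappa\|_\infty\leq1$. Then $\|\overline B\|_\infty\leq\int_{E\cap X_\La}|D|\dd m$. By Lemma \ref{lem:TI}, \eqref{eq:degree} and \eqref{eq:dual},
\begin{equation}\label{eq:upper}
m(E\cap X_\G)\,\|\alpha\|_1\leq\|M\|\int_{E\cap X_\La}|D|\dd m .
\end{equation}

Next let $B_\om=\operatorname{sign}(D(\om))\,\kappa'$, where $\kappa'$ is an invariant cocycle on $\G$ with $\|\kappa'\|_\infty\leq1$. Then $\overline B=\big(\int_{X_\La}|D|\dd m\big)\kappa'$ and $\|TB\|_\infty\leq m(X_\G)$. By \eqref{eq:degree} and \eqref{eq:dual},
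\[
\|M\|\int_{X_\La}|D|\dd m\leq m(X_\G)\,\|\alpha\|_1 .
\]
Together with \eqref{eq:upper} for $E=\Omega$, this proves the formula. Finally, suppose that $\|\alpha\|_1>0$ and take $E=\{D=0\}$ in \eqref{eq:upper}. We get $m(E\cap X_\G)=0$, so the invariant set $E$ is null.
\end{proof}

\section{Applications to aspherical manifolds}\label{sec:app}

\subsection{Proportionality}

We prove Theorem \ref{thm:prop} in a form that places no condition on the filling functions.

\begin{thm}\label{thm:general}
Let $M$ and $N$ be closed aspherical manifolds with fundamental groups $\G$ and $\La$ and with growth functions $\Phi$ and $\Psi$. Consider an ME coupling that is $\Phi$-integrable on $\G$ and $\Psi$-integrable on $\La$. If $\dim M=\dim N$, then \eqref{eq:star} holds. If $\dim M<\dim N$, then $\|N\|=0$.
\end{thm}

\begin{proof}
The second assertion is Theorem \ref{thm:degreePhi}(1) for $\alpha=[N]$.

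Suppose that the dimensions are equal. If both simplicial volumes vanish there is nothing to prove, so by symmetry we may assume $\|N\|>0$. Apply Theorem \ref{thm:degreePhi}(2) to $\alpha=[N]$. The formula shows that $\|M\|>0$. The function $D$ is integer-valued and almost nowhere zero, so $|D|\geq1$ and
\[
m(X_\G)\,\|N\|\geq m(X_\La)\,\|M\|.
\]
Since $\|M\|>0$, we can exchange $M$ and $N$ to get the opposite inequality.
\end{proof}

Theorem \ref{thm:prop} is the case $\Phi(t)=C(1+t)^p$, $\Psi(t)=C(1+t)^q$. Bounded couplings satisfy the hypotheses of Theorem \ref{thm:general} for all $M$ and $N$.

\begin{proof}[Proof of Corollary \ref{cor:npc}]
Amenability is an ME invariant \cite{Fur11}. If both groups are amenable, both sides of \eqref{eq:star} vanish. If neither is, apply Lemma \ref{lem:npc} and Theorem \ref{thm:prop}.
\end{proof}

\subsection{Sharpness of the exponent}\label{sec:sharp}

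Let $n\geq2$. Let $\G$ and $\La$ be torsion-free lattices in $\mathrm{SO}_0(n,1)$, with $\La$ cocompact and $\G$ not. The compact core of $\G\backslash\mathbb H^n$ has nonempty boundary, so it collapses to a finite aspherical complex $K$ of dimension $n-1$. By Leuzinger \cite{Leu14}, we can take $d_j=j/(j-1)$ for $2\leq j\leq n-1$. Hence $n-1$ is a filling exponent of $K$.

The group $\mathrm{SO}_0(n,1)$ is an ME coupling of $\G$ and $\La$. By Shalom \cite[3.7]{Sha00}, its fundamental domain can be chosen so that it is $\Lp^p$ on $\G$ for every $p<n-1$. The fundamental class of $\La\backslash\mathbb H^n$ has degree $n>\dim K$ and positive seminorm. So the conclusion of Theorem \ref{thm:degree}(1) fails for every $p$ below the filling exponent $n-1$.

\section{Orbit equivalent manifolds with unbounded simplicial volume}\label{sec:counter}

\subsection{Forests and matchings}

We begin with two lemmas on actions of a free group of rank $2$. The first constructs a one-ended spanning forest from sparse sets of markers, in the spirit of \cite{CGMT}, and adds a moment estimate.

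\begin{lem}\label{lem:forest}
Let a free group with basis $u,v$ act freely on a standard probability space $(X,\mu)$, preserving $\mu$. There is a measurable map $f\colon X\to X$ with $f(x)\in\{u^{\pm1}x,v^{\pm1}x\}$ such that:
\begin{enumerate}
\item[(1)] $f$ has no periodic point;
\item[(2)] the set $\past(x)=\{y: f^j(y)=x\text{ for some }j\geq0\}$ is finite for almost every $x$;
\item[(3)] for every integrable function $U\geq0$, the function $S(x)=\sum_{y\in\past(x)}U(y)$ is in $\Lp^p$ for all $p<1$.
\end{enumerate}
\end{lem}

\begin{proof}
Distances are measured in the Schreier graph, whose components are $4$-regular trees. For $n\geq0$, choose a Borel set $A_n$ that is maximal among the sets whose distinct points are at distance more than $n$ \cite{KST99}. Thus $A_0=X$, and every point lies within distance $n$ of $A_n$. The balls of radius $\lfloor n/2\rfloor$ around the points of $A_n$ are disjoint, so $\mu(A_n)\leq3^{-\lfloor n/2\rfloor}$.

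For $x\notin A_{n+1}$, choose measurably a neighbour $s_n(x)$ that is closer to $A_{n+1}$. Put
\[
P_n=\{s_n^j(x):\ x\in A_n,\ 0\leq j<\operatorname{dist}(x,A_{n+1})\}.
\]
This set is disjoint from $A_{n+1}$. Each map $s_n^j$ is piecewise given by group elements, so it does not increase measure. Therefore
\begin{equation}\label{eq:Pn}
\mu(P_n)\leq(n+1)\,3^{-\lfloor n/2\rfloor}.
\end{equation}
By Borel--Cantelli, almost every $x$ lies in only finitely many of the sets $A_n$ and $P_n$. If $n$ is the largest index with $x\in A_n$, then $x\in P_n$. So we can define
\[
\lev(x)=\max\{n: x\in P_n\},\qquad f(x)=s_{\lev(x)}(x).
\]

Suppose that $\lev(x)=n$. Then $f(x)$ lies in $P_n$ or in $A_{n+1}$, and in the second case $\lev(f(x))\geq n+1$. So the level does not decrease along a forward orbit. While it equals $n$, the distance to $A_{n+1}$ lies in $\{1,\dots,n+1\}$ and strictly decreases. This proves (1). It also shows that a forward orbit contains at most $n+1$ points of level $n$.

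Since the action preserves $\mu$, we can exchange the roles of $x$ and $y$ in the following integral:
\[
\int_{\{\lev=n\}}S\dd\mu=\int_XU(y)\cdot\#\{j\geq0:\lev(f^j(y))=n\}\dd\mu(y)\leq(n+1)\|U\|_1 .
\]
Taking $U=1$ proves (2). For $0<p<1$, H\"older's inequality gives
\[
\int_XS^p\dd\mu\leq\sum_{n\geq0}\big((n+1)\|U\|_1\big)^p\,\mu(P_n)^{1-p},
\]
which is finite by \eqref{eq:Pn}.
\end{proof}

The second lemma uses a spectral gap to control a matching, an idea familiar from work of Lyons and Nazarov \cite{LN11}.

\begin{lem}\label{lem:match}
Let a free group $L_0$ of rank $2$ act on $(X,\mu)$ by a Bernoulli shift. Let $\Xi=\Xi_1\sqcup\Xi_2$ be a standard probability space, and let $\pi\colon\Xi\to X$ restrict to a measure preserving embedding of each $\Xi_s$. Then there is a measurable map $\ell\colon\Xi\to L_0$, with integrable word length, such that $\xi\mapsto\ell(\xi)\pi(\xi)$ is an isomorphism of measure spaces from $\Xi$ to $X$.
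\end{lem}

\begin{proof}
List the elements of $L_0$ by nondecreasing length. For each element $l$ in turn, and for $s=1$ and then $s=2$, consider the unmatched points $\xi\in\Xi_s$ for which $l\pi(\xi)$ is unused. Match each of them with $l\pi(\xi)$ and put $\ell(\xi)=l$. Every step is injective and measure preserving.

Once all elements of length at most $j$ have been treated, the unmatched part $\Xi'$ of $\Xi$ and the unused part $V$ of $X$ have the same measure $\varepsilon_j$. The set $V'=\pi(\Xi')$ has measure at least $\varepsilon_j/2$, and no element of length at most $j$ moves a point of $V'$ into $V$.

Let $R$ be the Markov operator of the simple random walk on $L_0$. The functions of mean zero on $X$ form a multiple of the regular representation, so $R$ has norm $r=\sqrt3/2$ on them \cite{Kes59}. Hence
\[
0=\langle R^j\mathbf 1_{V'},\mathbf 1_V\rangle\geq\mu(V')\mu(V)-r^j\sqrt{\mu(V')\mu(V)} .
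\]
This gives $\varepsilon_j\leq\sqrt2\,r^j$. So almost all points of both spaces are matched, and $|\ell|$ has an exponential tail.
\end{proof}

\subsection{From a surface group to a free group}

Write the fundamental group of the closed surface $\Sigma$ of genus $3$ as
\[
\Pi=\langle a_1,b_1,a_2,b_2,a,b\mid a^{-1}b^{-1}ab=w\rangle,\qquad w=[a_1,b_1][a_2,b_2].
\]
It is the amalgam of the free groups $L=\langle a_1,b_1,a_2,b_2\rangle$ and $\langle a,b\rangle$ over the cyclic group $\langle w\rangle$. Let $F=L*\langle t\rangle$, a free group of rank $5$. The abelianization map $L\to\Z^4$ extends to homomorphisms
\[
\eta\colon\Pi\to\Z^4,\quad\eta(a)=\eta(b)=0,\qquad\qquad\eta'\colon F\to\Z^4,\quad\eta'(t)=0 .
\]

\begin{prop}\label{prop:OE}
The groups $\Pi$ and $F$ have free probability measure preserving actions with the same orbits, whose cocycles $A$ from $\Pi$ to $F$ and $A'$ from $F$ to $\Pi$ have the following properties:
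\begin{enumerate}
\item[(1)] $\eta'(A(\g,x))=\eta(\g)$ and $\eta(A'(\la,x))=\eta'(\la)$ for all $\g\in\Pi$, $\la\in F$ and almost every $x$;
\item[(2)] $A$ is in $\Lp^p$ for every $p<1$, and $A'$ is in $\Lp^1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Pi$ act on $X=[0,1]^\Pi$ by the Bernoulli shift, with the product measure $\mu$. For each of the six generators $s$ and each $x\in X$, draw an edge $(x,s)$ from $x$ to $sx$. We call it \textit{special} if $s\in\{a,b\}$. For each $x$, attach a face $Q_x$ along the loop
\[
x,\quad bx,\quad abx,\quad b^{-1}abx,\quad a^{-1}b^{-1}abx=wx,
\]
closed up by the eight edges that spell $w$. Each orbit is now a copy of the Cayley $2$-complex of $\Pi$, so it is simply connected.

\smallskip
\noindent\textit{Step 1: the dual tree.} Put $u=b^{-1}ab$ and $v=w^{-1}b$. The special sides of $Q_x$ are the four distinct edges
\[
(x,b),\qquad(ux,b),\qquad(bx,a),\qquad(wx,a).
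\]
So each special edge lies on exactly two faces. The edge $(ux,b)$ is shared by $Q_x$ and $Q_{ux}$, and the edge $(bx,a)$ is shared by $Q_x$ and $Q_{vx}$.

We have $bub^{-1}=a$ and $bvb^{-1}=a^{-1}ba$, so $u,v$ is a basis of $\langle a,b\rangle$. The special edges thus correspond bijectively to the edges of the Schreier graph of this basis. Let $f$ be given by Lemma \ref{lem:forest}, and let $\delta(x)$ be the special edge shared by $Q_x$ and $Q_{f(x)}$. The map $\delta$ is injective because $f$ has no point of period $2$.

\smallskip
\noindent\textit{Step 2: a spanning tree.} Delete all the edges $\delta(x)$, and call the remaining graph $\mathcal T$. We claim that $\mathcal T$ is a spanning tree on almost every orbit.

A deleted side of $Q_x$ other than $\delta(x)$ has the form $\delta(y)$ with $f(y)=x$. Go around $Q_x$ from one endpoint of $\delta(x)$ to the other, and argue by induction on the size of $\past(x)$. We obtain the following.
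\begin{itemize}
\item[$(*)$] The endpoints of $\delta(x)$ are joined by a path in $\mathcal T$ that consists of the undeleted sides of the faces $Q_y$, $y\in\past(x)$, with each side of each such face used once.
\end{itemize}
In particular $\mathcal T$ is connected on each orbit.

Suppose that $\mathcal T$ contains a cycle. It is the boundary of a nonzero finite integral $2$-chain $\sum_xc_xQ_x$. Since $f$ has no periodic point, there is $x$ with $c_x\neq0$ and $c_{f(x)}=0$. The deleted edge $\delta(x)$ then has coefficient $\pm c_x$ in the boundary, which is a contradiction. This proves the claim.

\smallskip
\noindent\textit{Step 3: the action of $F$.} The space $X\times\{a,b\}$ of special edges has total measure $2$. The injection $\delta$ is piecewise given by group elements, so it preserves measure. Hence the set $\Xi$ of undeleted special edges has measure $1$.

Choose a free subgroup $L_0$ of rank $2$ in the commutator subgroup of $L$. It acts on $X$ by a Bernoulli shift. Apply Lemma \ref{lem:match} to the maps $(y,s)\mapsto y$ and $(y,s)\mapsto sy$ from $\Xi$ to $X$. We obtain maps $\ell_0,\ell_1\colon\Xi\to L_0$ of integrable length such that
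\[
o_0(\xi)=\ell_0(\xi)\,y,\qquad o_1(\xi)=\ell_1(\xi)\,sy\qquad(\xi=(y,s))
\]
are isomorphisms from $\Xi$ to $X$. Let $t$ act by $o_1\circ o_0^{-1}$ and let $L$ act as before. This defines a measure preserving action of $F$.

The Schreier graph of $F$ is obtained from $\mathcal T$ by replacing each edge $\xi\in\Xi$ by an edge from $o_0(\xi)$ to $o_1(\xi)$. The new edge joins the same two $L$-orbits as the old one. In both graphs each $L$-orbit spans a tree, and collapsing these trees gives the same graph. By Step 2, the Schreier graph of $F$ is therefore a spanning tree on almost every $\Pi$-orbit. This means that $F$ acts freely, with the same orbits as $\Pi$.

\smallskip
\noindent\textit{Step 4: the cocycles.} Both cocycles restrict to the identity on $L$. For $\xi=(y,s)\in\Xi$,
\[
A'(t,o_0(\xi))=\ell_1(\xi)\,s\,\ell_0(\xi)^{-1}.
\]
This element lies in $\ker\eta$ and has integrable length. So $A'$ is in $\Lp^1$, and the cocycle identity gives $\eta(A'(\la,x))=\eta'(\la)$ for all $\la\in F$. The other equality in (1) follows from $A'(A(\g,x),x)=\g$.

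It remains to estimate $A$ on the generators $a$ and $b$. The \textit{$F$-length} of an edge $(y,s)$ is $|A(s,y)|$. It equals $1$ for edges that are not special. For $\xi=(y,s)\in\Xi$ we have $A(s,y)=\ell_1(\xi)^{-1}t\,\ell_0(\xi)$, so the $F$-length is integrable on $\Xi$.

Let $U(y)$ be the sum of the $F$-lengths of the undeleted sides of $Q_y$. It is integrable, since each special edge lies on two faces. By $(*)$, the $F$-length of $\delta(x)$ is at most $\sum_{y\in\past(x)}U(y)$. By Lemma \ref{lem:forest}(3), this is in $\Lp^p$ for all $p<1$. As $\delta$ preserves measure, (2) follows.
\end{proof}

\begin{rem}
The range of $p$ in Proposition \ref{prop:OE} is optimal. Indeed, Theorem \ref{thm:degree}(1), applied to a graph $K$ and to $\alpha=[\Sigma]$, shows that $A$ cannot be in $\Lp^1$.
\end{rem}

\subsection{Bundles over the surface of genus three}

Let $W$ be a closed hyperbolic $3$-manifold that fibres over the circle, with connected fibre $S$ \cite{Jor77}. Then $W\times W$ fibres over $T^2$, and its fundamental group is a semidirect product
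\[
P=J\rtimes\Z^2,\qquad J=\pi_1(S)\times\pi_1(S).
\]
For a group $G$ and a homomorphism $\rho\colon G\to\Z^2$, consider the fibre product
\[
G_\rho=\{(\g,(j,q))\in G\times P:\ \rho(\g)=q\}\cong J\rtimes_\rho G .
\]
It is generated by $J$ and by the lifts $\widehat\g=(\g,(1,\rho(\g)))$, and $\g\mapsto\widehat\g$ is a homomorphism.

\begin{lem}\label{lem:lift}
Let $\theta\colon\Z^4\to\Z^2$ be a homomorphism. Then $\Pi_{\theta\eta}$ and $F_{\theta\eta'}$ are orbit equivalent. The cocycle from the first group to the second is in $\Lp^p$ for all $p<1$, and the cocycle in the other direction is in $\Lp^1$.
\end{lem}

\begin{proof}
Let $X$ be the space of Proposition \ref{prop:OE}, and choose a free probability measure preserving action of $P$ on a space $Y$. As subgroups of $\Pi\times P$ and $F\times P$, both groups act freely on $X\times Y$. For $(\g,k)\in\Pi_{\theta\eta}$ we have
\[
(\g,k)\cdot(x,y)=(A(\g,x),k)\cdot(x,y),
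\]
and $(A(\g,x),k)$ belongs to $F_{\theta\eta'}$ by Proposition \ref{prop:OE}(1). The same holds in the other direction, so the two actions have the same orbits.

The cocycle is the identity on $J$. It sends $\widehat\g$ to the lift of $A(\g,x)$, whose length is at most a constant times $|A(\g,x)|$. The inverse cocycle is controlled by $A'$ in the same way. We conclude by Proposition \ref{prop:OE}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
We first treat $n=6$. For $d\geq1$, define $\theta_d\colon\Z^4\to\Z^2$ on the images of the generators of $L$ by
\[
a_1\mapsto(1,0),\qquad b_1\mapsto(0,1),\qquad a_2\mapsto(d-1,0),\qquad b_2\mapsto(0,1).
\]
Choose a smooth map $\Sigma\to T^2$ that induces $\theta_d\eta$. Up to sign, its degree is the sum over the three handles of the determinants of the images of the two generators. This sum is $1+(d-1)+0=d$.

Let $M_d\to\Sigma$ be the pullback of the bundle $W\times W\to T^2$ along this map. Its base and its fibre $S\times S$ are aspherical. So $M_d$ is a closed oriented aspherical $6$-manifold, with
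\[
\pi_1(M_d)=\Pi_{\theta_d\eta},\qquad\chi(M_d)=-4\chi(S)^2\neq0 .
\]
The bundle map $M_d\to W\times W$ has degree $\pm d$. Hence
\[
\|M_d\|\geq d\,\|W\times W\|\geq d\,\|W\|^2,
\]
which proves (1).

Next, the elements
\[
a_1,\qquad b_1,\qquad a_2a_1^{1-d},\qquad b_2b_1^{-1},\qquad t
\]
form a basis of $F$. The homomorphism $\theta_d\eta'$ sends the first two to $(1,0)$ and $(0,1)$, and it kills the other three. So the groups $F_{\theta_d\eta'}$ are all isomorphic to a single finitely generated group $H$. By Lemma \ref{lem:lift}, each $\pi_1(M_d)$ is orbit equivalent to $H$, with cocycles that satisfy the hypotheses of Lemma \ref{lem:compose} for every $p<1$. This proves (2).

For $n\geq8$, let $Y$ be a closed hyperbolic manifold of dimension $n-6\geq2$, and use the manifolds $M_d\times Y$. Their simplicial volumes are at least $d\,\|W\|^2\|Y\|$. For (2), take the product of the orbit equivalences above with one fixed free probability measure preserving action of $\pi_1(Y)$.
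\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:others}]
The integral foliated simplicial volume is finite and at least $\|M\|$ \cite{Sch05,LP16}. The minimal volume and the $n$-th power of the minimal volume entropy are finite and at least $c_n\|M\|$, where $c_n>0$ depends only on the dimension \cite{Gro82}. So all three invariants tend to infinity along the sequence $M_d$.
\end{proof}

\end{document}
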